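\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\fd}{\mathfrak d}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\vf}{\varphi}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Blow-up of smooth densities]{Finite time blow-up of smooth densities for the 2-D inhomogeneous Navier-Stokes system with variable viscosity and subcritical forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

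\begin{abstract}
For every non-constant viscosity law, we construct smooth solutions of the 2-D inhomogeneous incompressible Navier-Stokes system whose density becomes discontinuous in finite time. The fluid starts at rest, there is no vacuum, and the viscosity is as close to a constant as we wish in $L^\infty$. The external force is smooth before the singular time. Up to and including that time it is continuous and arbitrarily small in $H^s(\R^2)$ for some $s>0$. With constant viscosity, forces of this class never produce a singularity. The proof shows that a tapered filament of more viscous fluid amplifies strain, and that this amplification lets a small force build a smaller and more efficient copy of the filament.
\end{abstract}
\maketitle

\section{Introduction}

We ask whether smooth solutions of the following system can become singular:
\begin{equation}\label{INS}
\left\{\begin{array}{l}
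\p_t\rho+\dive(\rho u)=0,\qquad (t,z)\in\R^+\times\R^2,\\
\p_t(\rho u)+\dive(\rho u\otimes u)-\dive\bigl(2\mu(\rho)\cM(u)\bigr)+\na\Pi=f,\\
\dive u=0.
\end{array}\right.
\end{equation}
Here $\rho$, $u$ and $\Pi$ are the density, the velocity and the pressure, $\cM(u)=\frac12(\na u+\na^Tu)$, and $f$ is an external force. The viscosity $\mu$ is a smooth positive function on $]0,\infty[$.

For constant $\mu$ the answer is no. This goes back to Ladyzhenskaya and Solonnikov \cite{LS}. In the whole plane, Danchin \cite{Da} proved global well-posedness for large positive densities, with initial velocity and force in $H^s$ for any $s>0$.

For variable $\mu$, Lions \cite{Li} constructed global weak solutions and left their regularity open. Strong solutions exist for a short time \cite{Ab,CK}. If $\mu(\rho_0)$ is close to a constant in $L^\infty$, Desjardins \cite{De} obtained global $H^1$ bounds for the velocity; see \cite{PW} for recent extensions. These bounds do not make the velocity Lipschitz, so they propagate no regularity of the density.

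The known global regularity theorems for large velocities ask for more. The oscillation of the viscosity has to be small \emph{in terms of the other norms of the data}, or its gradient has to be small. This applies to regular densities \cite{AZ,FLW,HP,HW}, to the striated densities of Paicu and Zhang \cite{PZ}, and to H\"older patches \cite{GG,GGL}. Liao and Zimmermann \cite{LZ} allow large variations of the viscosity under a smallness condition involving the velocity, and they record the large data problem as open. Behind these results lies one question: is the smallness an artefact of the method, or can a transported viscosity really create a singularity?

For the forced system this question depends on the class of $f$. At small scales \eqref{INS} behaves like the stationary Stokes system. There the norm $\|f\|_{L^2}$ scales like $\|\na u\|_{L^\infty}$, so a force in $L^2$ can make $\na u$ unbounded even when $\mu$ is constant. A force in $H^s$ with $s>0$ is subcritical: its direct contribution to the strain at scale $r$ is $O(r^s)$. A singularity in this class must come from the coupling between the viscosity and the flow. We prove that such singularities exist.

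\begin{thm}\label{thm1}
Let $\bar\rho>0$ satisfy $\mu'(\bar\rho)\neq0$. For every sufficiently small $\e>0$ there exists $s\in]0,1[$ with the following property. For every $\kappa>0$ there are a positive density $\rho_0$ and a force $f$ with
\begin{gather*}
\rho_0-\bar\rho\in C_c^\infty(\R^2),\qquad \bigl\|\mu(\rho_0)/\mu(\bar\rho)-1\bigr\|_{L^\infty}=\e,\\
f\in C^\infty([0,1[;H^\infty)\cap C([0,1];H^s),\qquad \sup_{0\le t\le1}\|f(t)\|_{H^s}\le\kappa,
\end{gather*}
for which \eqref{INS}, with initial data $(\rho_0,0)$, has a solution such that:
\begin{itemize}
\item $\rho$ and $u$ are smooth on $[0,1[\times\R^2$, $u$ is supported in the unit ball, and $\|u(t)\|_{H^1}\le\kappa$;
\item for every $\beta\in]0,1]$,
\begin{equation}\label{blow}
\lim_{t\to1}\|\rho(t)\|_{C^\beta}=\infty,\qquad\text{and}\qquad \int_0^1\|\na u(t)\|_{L^\infty}\,dt=\infty;
\end{equation}
\item as $t\to1$, $\rho(t)$ converges on $\R^2\setminus\{0\}$ to a smooth function $\rho(1)$, and $\mu(\rho(1))$ takes both values $\mu(\bar\rho)$ and $(1+\e)\mu(\bar\rho)$ in every neighbourhood of the origin.
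\end{itemize}
\end{thm}

To our knowledge, this is the first singularity from smooth data for \eqref{INS} with a subcritical force.

\begin{rmk}
\begin{itemize}
\item Every non-constant law $\mu$ is covered, and $f\in C([0,1];L^p)$ with $p=2/(1-s)>2$.
\item There is no a priori bound on any H\"older norm of the density in terms of the initial data and $\|f\|_{L^\infty_t(H^s)}$. This remains so in the regime of Desjardins, with a velocity that is small in $H^1$.
\item The theorem does not settle the case $f=0$, nor that of a force which is smooth at the singular time. The exponent $s$ is small and depends on $\e$.
\end{itemize}
\end{rmk}

The proof combines three observations.

First, a thin filament of more viscous fluid shaped like a bow tie amplifies the strain along its axis. If it spans a range of scales of ratio $R$, a tiny motion of its surroundings stretches or compresses its centre by a power of $R$. Stokes flow is reversible, so this can be done many times in both directions.

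Second, a shear that is tiny in a stretched configuration has size one once the stretching is undone. Near the centre of the bow tie, a small force therefore generates deformations of size one.

Third, these deformations can turn the straight filament at the centre into a new bow tie, which is smaller and has a larger $R$. Repeating this costs less and less.

Several ideas are borrowed. Blow-up by an infinite sequence of stages, with the errors placed in a force, follows the approach of C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see \cite{CLM} for the inviscid inhomogeneous equations. The description of the strain near a hyperbolic point by an integral over larger scales is in the spirit of Kiselev and \v Sver\'ak \cite{KS}. Its feedback across many scales is in the spirit of Elgindi \cite{El}. Concentration of gradients by rough coefficients is classical \cite{Me}, and so is the reversibility of slow viscous flow \cite{Pu}. Producing new motions from a few by conjugation and splitting is standard in control theory; see \cite{AS} for fluids. None of the results of these papers is used below.

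\smallskip
\noindent\textbf{Notations.} We write $z=(x,y)$, $B_r=\{|z|<r\}$ and $U(z)=(-x,y)$. The flow of a stream function $\psi$ is the flow of $\na^\perp\psi=(-\p_y\psi,\p_x\psi)$, and $\PP$ is the Leray projector. We fix two even functions $\chi,F\in C_c^\infty(\R;[0,1])$ with
\[
\chi=1\text{ on }[-1,1],\quad\supp\chi\subset[-2,2],\qquad \supp F\subset\{1\le|\zeta|\le2\},\quad\max F=1.
\]
The constants $c,C$, and those implicit in $O(\cdot)$ and $\simeq$, depend only on $\chi$ and $F$ unless stated otherwise. The letter $R$ always denotes a large number of the form $2^J$ with $J\in\mathbb N$.

\section{Outline of the proof}\label{Sect2}

We look for a viscosity of the form $\mu(\bar\rho)(1+\e m)$. Inertia is ignored until the end of this section.

\begin{defi}
A \emph{motion} is a smooth pair $(m,u)$, depending on $z\in\R^2$ and on a parameter $\sigma$ in a compact interval, such that $0\le m\le1$, $\dive u=0$ and $\p_\sigma m+u\cdot\na m=0$. Its \emph{defect} is the supremum over $\sigma$ of
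\[
\fd(m,u)=\inf_{\pi\in C^\infty}\bigl\|\dive\bigl(2(1+\e m)\cM(u)\bigr)-\na\pi\bigr\|_{L^2}.
\]
Its \emph{size} on a ball $B$ is the supremum over $\sigma$ of $\|m\|_{C^2(B)}+\|u\|_{C^3(B)}+\|\p_\sigma u\|_{C^1(B)}$. A \emph{chain} is a finite sequence of motions parametrized by $[0,1]$, each starting from the final value of $m$ in the previous one.
\end{defi}

The defect is invariant under the dilations $(m,u)\mapsto(m(\cdot/r),ru(\cdot/r))$. If $u$ has compact support, then $\fd(m,u)=\|\PP\dive(2(1+\e m)\cM(u))\|_{L^2}$.

For $h>0$ and an affine function $\theta(\sigma)$, the \emph{straight filament}
\begin{equation}\label{lam}
m=F(e^{-\theta}y/h),\qquad u=\theta'U
\end{equation}
is a motion with zero defect, as one sees by taking $\pi=2\e\theta'm$. A motion which coincides with \eqref{lam} outside $B_r$ is called \emph{local}, with thickness $h$, strain $\theta$ and radius $r$.

\begin{defi}\label{defamp}
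Given $c_0,C_0>0$, an \emph{amplifier of order $R$} is a motion $(m^\theta,u^\theta)$, parametrized by $|\theta|\le c_0\log R$, such that:
\begin{itemize}
\item $u^\theta$ is supported in $B_1$, the defect is at most $R^{-c_0}$, and the size on $B_1$ is at most $R^{C_0}$;
\item for some $\varrho<1$ and some $h\in[R^{-C_0},R^{-10}\varrho]$,
\[
(m^\theta,u^\theta)=\bigl(F(e^{-\theta}y/h),U\bigr)\quad\text{in }B_\varrho.
\]
\end{itemize}
We say that $m$ \emph{carries} an amplifier in $B_r$ if $m(r\,\cdot)=m^0$. This depends only on the restriction of $m$ to $B_r$.
\end{defi}

Thus an amplifier has a strain rate equal to one at its centre, while its defect is tiny.

We now define the bow tie. For $\lambda\in[1,2]$ let
\begin{equation}\label{g}
g_\lambda(x)=\tfrac12\lambda(\log2)\,x^2\chi(2x),
\end{equation}
and let $H_\lambda$ be the derivative of the time $-1$ map of $\dot x=g_\lambda'(x)$. This function is smooth, even and positive. It equals $2^{-\lambda}$ for $|x|\le1/2$ and $1$ for $|x|\geq1$. Given $\alpha\in]0,1]$, $\phi_0>0$ and $R=2^J$, set
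\begin{equation}\label{hR}
h_{R,\phi_0}(x)=\phi_0\prod_{j=0}^{20J-1}H_{\lambda_j}(2^jx),\qquad
\lambda_j=\begin{cases}1+\alpha,&j<J,\\2,&j\ge J.\end{cases}
\end{equation}

In Sections \ref{Sect3} and \ref{Sect4} we show that a straight filament can be given this shape at a small cost, provided large strains are free.

\begin{prop}\label{taper}
There is $C_*\geq1$ with the following property. Let $\e,\alpha\in]0,1]$, let $N\geq\log R$ be a large integer, and assume that $\phi_0=N^{-C_*}\geq R^{-1}$. Then there is a chain of at most $CN\log R$ local motions which leads from $F(y/\phi_0)$ to $F(y/h_{R,\phi_0}(x))$. These motions have thickness $\phi_0$, radius $R$, defect at most $CN^{-2}$ and size at most $R^C$ on $B_R$. Their strain is continuous along the chain, vanishes at its two ends, and satisfies $|\theta|\le\log N$.
\end{prop}

In Sections \ref{Sect5} and \ref{Sect6} we show that a compression turns the bow tie into an amplifier.

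\begin{prop}\label{activ}
For every sufficiently small $\e>0$ there are $\alpha,c_0,\phi_1\in]0,1[$ and $C_0\geq1$ with the following property. If $R$ is large and $R^{-1}\le\phi_0\le\phi_1$, there is a local motion which starts from $F(y/h_{R,\phi_0}(x))$ and is parametrized by its strain $\theta\in[0,t_*]$, with $t_*\le\log(1/\phi_0)$. It has thickness $\phi_0$, radius $R^2$, defect at most $R^{-1/4}$ and size at most $R^{C_0}$ on $B_{R^2}$. Its final state carries an amplifier of order $R$, with constants $c_0,C_0$, in $B_r$ for some $r\in[1,R^2]$.
\end{prop}

From now on in this section, $\e,\alpha,c_0,C_0$ are fixed and all constants may depend on them. The two propositions imply that amplifiers reproduce themselves.

\begin{prop}\label{stage}
There are $c_1>0$ and $C_1\geq1$ with the following property. Assume that $R$ is large, that $R\le R'\le R^2$, and that $m$ carries an amplifier of order $R$ in $B_1$. Then there is a chain of $\mathcal N\le R$ motions starting from $m$, with velocities supported in $B_1$, defects at most $R^{-c_1}/\mathcal N$ and sizes at most $R^{C_1}$ on $B_1$. Its final state carries an amplifier of order $R'$ in $B_r$ for some $r\in[R^{-C_1},R^{-1}]$, and takes the values $0$ and $1$ in $B_1\setminus B_r$.
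\end{prop}

\begin{proof}
Let $(m^\theta,u^\theta)$, $h$ and $\varrho$ be as in Definition \ref{defamp}. Consider a local motion $(\wt m,\wt u)$ of thickness $h$, radius less than $\varrho$ and strain $|\theta|\le c_0\log R$. We \emph{insert} it in the amplifier by taking $(\wt m,\wt u)$ in $B_\varrho$ and $(m^\theta,\theta'u^\theta)$ outside. This gives a motion with velocity supported in $B_1$. Its viscous stress is that of $(m^\theta,\theta'u^\theta)$, plus that of $(\wt m,\wt u)$, minus that of \eqref{lam}. Hence its defect is at most
\begin{equation}\label{insert}
|\theta'|R^{-c_0}+\fd(\wt m,\wt u).
\end{equation}

Take $N=\lfloor R^{c}\rfloor$ with $c=c_0/(10C_*)$, and $\phi_0=N^{-C_*}$. Apply Proposition \ref{taper} and then Proposition \ref{activ}, both with $R'$ in place of $R$, and reparametrize the last motion by $[0,1]$. Dilate all these motions by the factor $\ell=h/\phi_0$, which lies in $[R^{-C_0},R^{-9}\varrho]$. They then have thickness $h$ and radius at most $R'^2\ell\le R^{-5}\varrho$. Their strains are bounded by $C_*\log N\le c_0\log R$, so they can be inserted.

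We obtain $\mathcal N\le CN\log R$ motions. By \eqref{insert} their defects are at most
\[
CN^{-2}+C(R^{-c_0}+R^{-1/4})\log R\le CN^{-2}.
\]
This gives the bound on the defects with $c_1=c/2$. The sizes are bounded by a fixed power of $R$, and the new amplifier lies in a ball of radius between $\ell$ and $R^{-5}\varrho$. In $B_\varrho\setminus B_{\varrho/2}$ the final state is a straight filament of thickness much smaller than $\varrho$, so it takes the values $0$ and $1$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Since $\mu'(\bar\rho)\neq0$, for small $\e$ there is a smooth, positive, strictly monotone function $\mathcal R$ on $[0,1]$ with $\mathcal R(0)=\bar\rho$ and $\mu(\mathcal R(m))=\mu(\bar\rho)(1+\e m)$.

Put $C_2=C_1+3$, $\eta=1/(2C_2)$ and $C_3=C_1/\eta$. Take $R_1$ large, and let $R_{n+1}$ be the smallest power of $2$ which is at least $R_n^{1+\eta}$. Set $r_1=R_1^{-C_2}$. Proposition \ref{activ}, followed by a dilation and a cut-off outside $B_{r_1}$, gives $m_1\in C_c^\infty$ which carries an amplifier of order $R_1$ in $B_{r_1}$.

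Apply Proposition \ref{stage} repeatedly, after dilating $B_{r_n}$ to $B_1$. The $n$-th chain leads from $m_n$ to a state $m_{n+1}$ which carries an amplifier of order $R_{n+1}$ in $B_{r_{n+1}}$, where $R_n^{-C_1}\le r_{n+1}/r_n\le R_n^{-1}$. By induction,
\begin{equation}\label{rn}
R_n^{-C_3}\le r_n\le R_n^{-C_2}.
\end{equation}

We run the $n$-th chain during the time interval $[1-2^{1-n},1-2^{-n}]$, giving each of its $\mathcal N_n$ motions the time $\tau_n=2^{-n}/\mathcal N_n$. On each subinterval let $\sigma(t)$ increase from $0$ to $1$, with all derivatives vanishing at the endpoints and with $|\sigma'|^2+|\sigma''|\le C\tau_n^{-2}$. If $(m_\sigma,u_\sigma)$ is the corresponding motion in $B_1$, set
\[
\rho(t,z)=\mathcal R\bigl(m_{\sigma(t)}(z/r_n)\bigr),\qquad u(t,z)=\sigma'(t)\,r_n\,u_{\sigma(t)}(z/r_n),
\]
and
\[
f=\rho(\p_tu+u\cdot\na u)-\PP\dive\bigl(2\mu(\rho)\cM(u)\bigr).
\]
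This defines a smooth solution of \eqref{INS} on $[0,1[$ with $\rho_0=\mathcal R(m_1)$ and $u(0)=0$. Moreover $f\in C^\infty([0,1[;H^\infty)$.

If $R_1$ is large, then $2^n\le R_n^{c_1/2}$ for all $n$; we may assume $c_1\le1$, so that $\tau_n^{-1}\le R_n^2$. During the $n$-th chain, the dilation invariance of the defect and \eqref{rn} give
\[
\|f(t)\|_{L^2}\le C\tau_n^{-2}r_n^2R_n^{2C_1}+C\,2^nR_n^{-c_1}\le CR_n^{-c_1/2}.
\]
The bound on the sizes and \eqref{rn} give $\|f(t)\|_{H^1}\le R_n^{C_4}$, with $C_4$ independent of $n$ and $R_1$. Choose $s>0$ so small that $sC_4-(1-s)c_1/2\le-c_1/4$. By interpolation,
\[
\|f(t)\|_{H^s}\le CR_n^{-c_1/4}.
\]
Also $\|u(t)\|_{H^1}\le C\tau_n^{-1}r_nR_n^{C_1}\le C/R_n$. Thus $f$ extends continuously in $H^s$ by $f(1)=0$, and both smallness assertions hold if $R_1$ is large.

During the $n$-th chain the ball $B_{r_n}$ is invariant and contains points where $\rho=\mathcal R(0)$ and points where $\rho=\mathcal R(1)$. Hence $\|\rho(t)\|_{C^\beta}\geq c\,r_n^{-\beta}$. The integral in \eqref{blow} is infinite, since otherwise $\rho$ would remain uniformly Lipschitz. After the $n$-th chain the density no longer changes outside $B_{r_{n+1}}$. The last assertion of the theorem therefore follows from the last assertion of Proposition \ref{stage}.
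\end{proof}

\section{The transport of a thin filament}\label{Sect3}

A thin filament has little influence on the surrounding flow, but the shear rate inside it has to be divided by the viscosity. We build this correction into the flow map, so that the transport equation remains exact.

Let $X_\sigma:(a,b)\mapsto z$ be a smooth family of orientation and area preserving diffeomorphisms of $\R^2$, with Eulerian velocity $u$. We assume that for some $K\geq2$:
\begin{itemize}
\item[(i)] $X$ and its derivatives in $(\sigma,a,b)$ of order at most $10$ are bounded by $K$ on the rectangle $\mathcal Q=\{|a|\le K,\ |b|\le2\}$;
\item[(ii)] for $|a|\geq K-1$, the map has the form $X_\sigma(a,b)=(\xi_\sigma(a),b/\xi_\sigma'(a))$, and $u=\theta'U$ at these points.
\end{itemize}
We define
\[
k(\sigma,a)=\frac{\p_aX\cdot\p_bX}{|\p_aX|^2}\Big|_{b=0}.
\]
This function vanishes for $|a|\geq K-1$.

\begin{lem}\label{thin}
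There is $C$ such that the following holds for $0<h\le K^{-C}$. There are area preserving diffeomorphisms $\Sigma_\sigma$, equal to the identity outside $\mathcal Q$, such that the motion $(\wt m,\wt u)$ obtained by transporting $F(b/h)$ with $X_\sigma\circ\Sigma_\sigma$ satisfies
\begin{equation}\label{thin1}
\fd(\wt m,\wt u)\le\|\Delta u\|_{L^2}+K^Ch^{1/2}+4|\theta'|\,\|\p_x\wt m\|_{L^2(X_\sigma(\{|a|\geq K\}))}.
\end{equation}
The map $\Sigma_\sigma$ depends only on $h$ and $k(\sigma,\cdot)$, and it is the identity when $k(\sigma,\cdot)\equiv0$. On $X_\sigma(\mathcal Q)$, the derivatives of $\wt m$ and $\wt u$ of order at most $3$ are bounded by $(K/h)^C$.
\end{lem}

\begin{proof}
Let $\nu(b)=1+\e F(b/h)$. Define $\widehat G$ by $\widehat G''=(1+\e F)^{-1}-1$ and $\widehat G(0)=\widehat G'(0)=0$, and put $G(b)=h^2\widehat G(b/h)\chi(b)$. Then $G''=1/\nu-1$ for $|b|\le1$, and $|G(b)|\le Ch|b|$. For $|b|\geq2h$ every derivative of $G$ is $O(h)$.

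Let $\Sigma^\vartheta_\sigma$ be the flow, in an auxiliary time $\vartheta$, of
\[
\dot a=k(\sigma,a)G'(b),\qquad \dot b=-\p_ak(\sigma,a)G(b),
\]
and set $\Sigma_\sigma=\Sigma_\sigma^1$. Differentiating in $\sigma$ shows that $\wt u-u$ is the push-forward by $X_\sigma$ of $(\p_b\mathcal H,-\p_a\mathcal H)$, where
\[
\mathcal H=\int_0^1(\p_\sigma k\,G)\circ\Sigma_\sigma^{-\vartheta}\,d\vartheta.
\]

For $|b|\geq3h$ these trajectories stay in $|b|\geq2h$. Hence there $\wt m=0$ and $|\na^2(\wt u-u)|\le K^Ch$.

Consider next the layer $\{|a|\le K,\ |b|\le3h\}$, which has area $12Kh$. Call a function $r$ on this layer \emph{negligible} if $|r|\le K^Ch$ and $|\na r|\le K^C$. This class is stable under multiplication by $\nu(b)$ and by $G''(b)$. In the variables $(a,b/h)$, the vector field defining $\Sigma_\sigma^\vartheta$ is $O(K^Ch)$ together with its derivatives up to order $6$. Hence so is $\Sigma_\sigma^\vartheta-\mathrm{Id}$. It follows that $\wt m-F(b/h)$ and the second derivatives of $\mathcal H-\p_\sigma k\,G$ are negligible. This also gives the last assertion of the lemma.

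Let $\tau=\p_aX/|\p_aX|$, $n=\tau^\perp$, $d_1=\tau\cdot\cM(u)\tau$ and $d_2=\tau\cdot\cM(u)n$, all evaluated at $b=0$. Since $X$ preserves area, at $b=0$ we have
\[
\p_bX-k\,\p_aX=n/|\p_aX|,\qquad\na b=|\p_aX|\,n.
\]
The derivative in $\sigma$ of $\p_iX\cdot\p_jX$ is $2\p_iX\cdot\cM(u)\p_jX$. Therefore $|\p_aX|^2\p_\sigma k=2d_2$. The only part of $\na(\wt u-u)$ that is not negligible is $\p_\sigma k\,G''\,\p_aX\otimes\na b$. So, up to negligible terms,
\begin{align*}
\cM(u)&=d_1(\tau\otimes\tau-n\otimes n)+d_2(\tau\otimes n+n\otimes\tau),\\
\cM(\wt u)&=d_1(\tau\otimes\tau-n\otimes n)+\frac{d_2}{\nu}(\tau\otimes n+n\otimes\tau).
\end{align*}
With $\pi=-2(\nu-1)d_1$ we obtain, again up to negligible terms,
\[
2(1+\e\wt m)\cM(\wt u)-2\cM(u)-\pi\,\mathrm{Id}=4(\nu-1)d_1\,\tau\otimes\tau.
\]
Since $|\tau\cdot\na b|\le K^C|b|$, the divergence of the left-hand side is bounded by $K^C$ in the layer.

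Finally, for $|a|\geq K$ the last identity is exact, with $\tau=\pm(1,0)$ and $d_1=-\theta'$. There the divergence equals $-4\e\theta'(\p_x\wt m,0)$. Adding the three contributions proves \eqref{thin1}.
\end{proof}

\section{The tapering of a filament}\label{Sect4}

\begin{proof}[Proof of Proposition \ref{taper}]
We create the factors of \eqref{hR} one at a time, in the order of increasing $j$. Suppose that the first $j$ factors are present, and dilate by $2^j$. The state is then $F(y/h(x))$, where $h$ is equal on $[-1,1]$ to a constant $\eta\in[R^{-21},\phi_0]$. Moreover
\[
c\le h(x)/\eta\le C(1+|x|)^2,
\]
and the derivatives of $\log h$ are bounded. We have to replace $h$ by $hH_\lambda$, where $\lambda=\lambda_j$.

Write $g=g_\lambda$. The flow of $\psi_*=-yg'(x)$ does this in unit time. We first produce its effect near the axis $\{y=0\}$ by $O(N)$ smooth paths of area preserving maps, each with a velocity satisfying
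\begin{equation}\label{cheap}
\|\Delta u\|_{L^2}\le CN^{-2}.
\end{equation}

\noindent$\bullet$ \underline{Elongated stream functions.}
Let $\Psi\in C_c^\infty$ be fixed, let $L\geq1$, and put $\psi=L^2\Psi(x/L,\,y/(LN^2))$. For $|\vartheta|\le1$, the time $\vartheta$ map of $\psi$ is obtained in three steps. We follow $U$ from $\theta=0$ to $\theta=-\log N$. We then follow the flow of $\vartheta L^2\Psi(z/(LN))$ for unit time. Finally we follow $U$ back to $\theta=0$. In the first and third steps $\Delta u=0$, and in the second
\[
\|\Delta u\|_{L^2}\le CL^2(LN)^{-3}LN=CN^{-2}.
\]
The same holds with the roles of $x$ and $y$ exchanged, using $\theta=\log N$.

\noindent$\bullet$ \underline{Tilting the filament.}
The linear map $T(x,y)=(x-y/2,\,x+y/2)$ is the time one map of $y^2/4$ followed by the time one map of $x^2/2$. We cut these two stream functions off into elongated ones, with $L=100N^2$. This gives a map $\wt T$, supported in $B_{CN^4}$, which equals $T$ on $B_{10N^2}$. Both $\wt T$ and $\wt T^{-1}$ are produced by six paths satisfying \eqref{cheap}.

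\noindent$\bullet$ \underline{Stretching along the diagonal.}
The functions
\[
\psi_1=g(x)\chi(y/N^2),\qquad\psi_2=-g(y)\chi(x/N^2)
\]
are elongated, with $L=1$. Let $\Phi^1_\vartheta$, $\Phi_\vartheta^2$ and $\Phi_\vartheta$ be the flows of $\psi_1$, $\psi_2$ and $\psi_1+\psi_2$. Set
\[
Y_\vartheta=\Phi_\vartheta\circ(\Phi_\vartheta^2\circ\Phi^1_\vartheta)^{-1},\qquad0\le\vartheta\le1/N.
\]
The supports of $\psi_1$ and $\psi_2$ meet only in $[-1,1]^2$, and their derivatives are bounded independently of $N$. So $Y_\vartheta$ is the identity outside $[-2,2]^2$. Its velocity vanishes at $\vartheta=0$, and is therefore $O(1/N)$ in $C^2$. Hence the path $\sigma\mapsto Y_{\sigma/N}$ satisfies \eqref{cheap}.

Thus $\Phi_{1/N}=Y_{1/N}\circ\Phi^2_{1/N}\circ\Phi^1_{1/N}$ is produced exactly by seven paths, and $\Phi_1$ by $7N$ paths. We apply $\wt T$, then $\Phi_1$, then $\wt T^{-1}$. Since $\wt T=T$ on the preimage of the support of $\psi_1+\psi_2$, the result is the time one map of $\psi'=(\psi_1+\psi_2)\circ T$. For $|y|\le1$,
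\begin{equation}\label{cubic}
\psi'=g(x-y/2)-g(x+y/2)=\psi_*+y^3q(x,y),
\end{equation}
where $q$ is smooth, has bounded derivatives, and vanishes for $|x|\geq2$.

\noindent$\bullet$ \underline{Removing the cubic term.}
Let $\Phi^*_\sigma$ and $\Phi'_\sigma$ be the flows of $\psi_*$ and $\psi'$. The path $\Phi_\sigma^*\circ(\Phi'_\sigma)^{-1}$ has the stream function $(\psi_*-\psi')\circ(\Phi_\sigma^*)^{-1}$. By \eqref{cubic}, near the axis this is $y^3$ times a smooth function supported in $|x|\le2$.

Multiply this stream function by $\chi(N^4y)$. The product has bounded third derivatives and is supported in a set of area $O(N^{-4})$. Its flow therefore satisfies \eqref{cheap}. After this last path, the total map equals $\Phi_1^*$ on $\{|y|\le cN^{-4}\}$, and it is the identity for $|x|\geq CN^2$. If $C_*$ is large, the filament is contained in the union of these two regions.

\noindent$\bullet$ \underline{Taking the viscosity into account.}
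The change of variables
\[
a=\int_0^x\frac{h(x')}{\eta}\,dx',\qquad b=\frac{\eta y}{h(x)}
\]
preserves area and turns the initial state into $F(b/\eta)$. Let $X$ be its inverse, followed by the paths above.

At the end of each group of seven paths, the accumulated map is $\Phi_{i/N}\circ\wt T$ for some $i\le N$. Hence at every moment $X$ is a composition of a bounded number of maps whose derivatives are bounded by a fixed power of $N$. Assumptions (i) and (ii) of Section \ref{Sect3} thus hold on each path with $K=N^C$, where $C$ does not depend on $C_*$.

We apply Lemma \ref{thin} to each path. The resulting motions form a chain, because $\Sigma$ depends only on $k$. At the beginning and at the end we have $k\equiv0$. So the chain leads exactly from $F(y/h)$ to $F(y/(hH_\lambda))$.

Each of the at most $20J$ dyadic intervals on which $h$ is not constant contributes at most $C\phi_0$ to $\|\p_xF(y/h)\|_{L^2}^2$. The strain multiplies this norm by at most $N$. Hence \eqref{thin1} and \eqref{cheap} bound the defects by
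\[
CN^{-2}+N^C\phi_0^{1/2}+CN\log N\,(\phi_0\log R)^{1/2}.
\]
This is at most $CN^{-2}$ if $C_*$ is large.

We now undo the dilation. The motions are local with radius $N^C\le N^{C_*}\le R$. Their sizes are at most $R^C$, since $\eta\geq R^{-21}$ and $2^j\le R^{20}$. There are $20J$ values of $j$, so the total number of motions is at most $CN\log R$.
\end{proof}

\section{The bow tie under compression}\label{Sect5}

Let $h=h_{R,\phi_0}$ and $m_0=F(y/h(x))$. The opening angle of this filament is described by
\[
\vf_0(a)=\phi_0\min\{a^{-1},\,a^\alpha,\,R^{1-\alpha}a\},\qquad a>0.
\]
Indeed $h(x)\simeq x\vf_0(x)$ for $x\geq R^{-20}$, and $|(x\p_x)^i\log h|\le C_i$ for $i\geq1$. We first keep only the part
\[
w_0=\chi(x/R)\bigl(1-\chi(2R^{20}x)\bigr)m_0
\]
of the filament, and solve
\begin{equation}\label{ST}
\p_tw+u\cdot\na w=0,\qquad\dive\bigl(2(1+\e w)\cM(u)\bigr)=\na\pi,\qquad\dive u=0,
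\end{equation}
with $\na(u-U)\in L^2$ and $u(t,0)=0$. The elliptic part reads
\begin{equation}\label{P}
\na u=\na U+\e\cP(w\cM(u)),
\end{equation}
where $\cP$ is a Fourier multiplier, homogeneous of degree zero and smooth away from the origin.

For small $\e$ and $k\geq2$, equation \eqref{P} gives $\na(u-U)\in H^k$ when $w\in H^k$. By the usual theory of transport equations, \eqref{ST} has a smooth solution as long as $\|w\|_{H^4}$ stays bounded. The function $w$ is even in $x$ and in $y$, and the stream function of $u$ is odd in $x$ and in $y$.

If $\Delta v+2\dive(w\cM(U))$ is a gradient and $v=\na^\perp\psi$, then $\Delta^2\psi=-4\p_x\p_yw$. We draw two consequences.

First, the entries of the symbol of $w\mapsto\cP(w\cM(U))$ are multiples of $\omega_1\omega_2\omega_i\omega_j/|\omega|^4$, where $\omega$ is the frequency.

Second, consider a source $G$ with the symmetries of $w\cM(u)$ and supported away from the origin. By symmetry, $\cP G(0)=(\int\Gamma:G)\na U$ for a kernel with $|\Gamma|\le C|z|^{-2}$. The fundamental solution of $\Delta^2$ is $|z|^2\log|z|/(8\pi)$, so
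\begin{equation}\label{kernel}
\Gamma(z):\cM(U)=-\frac1{2\pi}\p_x^2\p_y^2\bigl(|z|^2\log|z|\bigr)=\frac{\cos(4\arg z)}{\pi|z|^2}.
\end{equation}

The strain felt at scale $r$ is
\begin{equation}\label{S}
S(r,t)=1+\e\int_{|z|>r}w\,\Gamma:\cM(u)\,dz.
\end{equation}
Let $X_t$ be the flow of $u$, and write $X_t(a,0)=(\xi(a,t),0)$. We define
\[
A(a,t)=\log\frac a{\xi(a,t)},\qquad\vf(a,t)=\vf_0(a)e^{2A(a,t)},\qquad\phi(\xi(a,t),t)=\vf(a,t).
\]
Thus $\vf$ and $\phi$ are the expected opening angle in Lagrangian and Eulerian variables. We often omit $t$.

We use the commuting vector fields $Z_1=x\p_x$ and $Z_2=y\p_y$. With $q=(u^1/x,\,u^2/y)$ we have $u\cdot\na=q_1Z_1+q_2Z_2$. Let $\Xi_t$ be the flow in the coordinates $(\log x,\log y)$ of the first quadrant; its velocity is $q$. Put
\[
Q_a=\{a\le x\le2a,\ 0<y\le Cx\vf_0(x)\},
\]
with $C$ so large that these boxes cover the support of $w_0$ in the first quadrant. Finally, write
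\[
Z^\beta w=g_\beta+e_\beta,\qquad g_\beta=(Z^\beta w_0)\circ X_t^{-1}.
\]

We argue by continuity. For a small constant $\phi_*$, we assume that $\vf\le\phi_*$ and that, for all $a>0$,
\begin{gather}
|a\p_aA|\le1/20,\label{H1}\\
\bigl|\Xi_t-(\log x-A(x),\log y+A(x))\bigr|+|\na\Xi_t-\mathrm{Id}|+|\na^2\Xi_t|\le1/2\quad\text{on }Q_a,\label{H2}\\
\|e_\beta\|_{L^2(X_tQ_a)}\le\xi(a)\vf(a)\quad\text{for }|\beta|\le4.\label{H3}
\end{gather}
These assumptions imply:
\begin{itemize}
\item $|r\p_r\log\phi|\le6/5$;
\item $|y|\simeq|x|\phi(|x|)$ on $\supp w$, and $|X_tQ_a|\simeq\xi(a)^2\vf(a)$;
\item $|Z^\beta w|\le C$ for $|\beta|\le2$, and $|g_\beta|+|Z_1g_\beta|\le C$ for $|\beta|\le4$.
\end{itemize}
We fix $\phi_*$ so small that all the sets $X_tQ_a$ lie in $\{|y|\le x/10\}$.

Let $\cA_r=\{r/8\le|z|\le8r\}$ and $\cC_r=\{r/4\le x\le4r,\ |y|\le x\}$.

\begin{lem}\label{ell}
If $\e$ is small, then under these assumptions $S$ is positive and non-increasing in $r$. With $S=S(r)$ and $\phi=\phi(r)$, we have $|S(r')-S|\le C\e\phi S$ for $r/2\le r'\le2r$, and
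\begin{align}
\|Z^\beta\na(u-SU)\|_{L^2(\cA_r)}+\|Z^\beta(q-(-S,S))\|_{L^2(\cC_r)}&\le C\e r\phi S,\qquad|\beta|\le4,\label{E1}\\
\|Z^\beta(q-(-S,S))\|_{L^\infty(\cC_r)}&\le C\e\phi S,\qquad\ |\beta|\le2,\label{E2}\\
\|\cM_{12}(u)/y\|_{L^2(\cC_r)}+\|\p_y\cM_{12}(u)\|_{L^2(\cC_r)}&\le C\phi^{1/2}S.\label{E3}
\end{align}
Moreover, for $r'<r$,
\begin{equation}\label{E4}
S(r')-S(r)\simeq\e\int_{r'<|z|<r}\frac{w(z)S(|z|)}{|z|^2}\,dz.
\end{equation}
\end{lem}

\begin{proof}
Put $v_r=u-S(r)U$ and
\[
E(r)=\frac1r\sum_{|\beta|\le4}\|Z^\beta\na v_r\|_{L^2(\cA_r)},\qquad
\overline S(r)=\sup_{r'}\min\Bigl\{\frac r{r'},\frac{r'}r\Bigr\}^{1/10}|S(r')|.
\]
Split $w=\sum w_j$ with a smooth radial dyadic partition of unity, where $w_j$ is supported in $r_j/2\le|z|\le2r_j$ and $r_j=2^j$. Let $G_j=w_j\cM(u)$, and write $\phi_j,\overline S_j,E_j$ for the values of $\phi,\overline S,E$ at $r_j$.

The support of $w_j$ lies in boxes where $|x|\simeq r_j$ and $|y|\simeq r_j\phi_j$. The Sobolev inequality in such a box gives
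\begin{equation}\label{sob}
|Z^\beta\na v_{r_j}|\le C\phi_j^{-1/2}E_j\quad\text{on }\supp w_j,\qquad|\beta|\le2.
\end{equation}
Also $\|Z^\beta w_j\|_{L^2}\le Cr_j\phi_j^{1/2}$ for $|\beta|\le4$. In the Leibniz formula, we estimate $Z^\beta w_j$ in $L^\infty$ if $|\beta|\le2$, and otherwise we use \eqref{sob}. This gives
\begin{equation}\label{prod}
\sum_{|\beta|\le4}\|Z^\beta(w_j\cM(v_{r_j}))\|_{L^2}\le Cr_jE_j,\qquad\|G_j\|_{L^1}\le Cr_j^2(\phi_j\overline S_j+E_j).
\end{equation}

The commutator of $Z_i$ with a multiplier of symbol $p$ has symbol $-\omega_i\p_{\omega_i}p$. Hence $\cP$ is bounded for the norm $\sum_{|\beta|\le4}\|Z^\beta\cdot\|_{L^2}$. Moreover, all the symbols obtained in this way from $w\mapsto\cP(w\cM(U))$ are $O(|\omega_1|/|\omega|)$.

Let $g$ be supported in $\{|x|\simeq r_j,\ |y|\le Cr_j\phi_j\}$, with $|g|+|Z_1g|\le C$. Integrating first in $\omega_2$, we find
\[
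\int\frac{\omega_1^2}{|\omega|^2}|\widehat g|^2\,d\omega\le C\Bigl(\int\|g(\cdot,y)\|_{\dot H^{1/2}(\R)}\,dy\Bigr)^2\le C(r_j\phi_j)^2.
\]
We apply this to the terms of $Z^\beta w_j$ which contain some $g_\gamma$, and we apply \eqref{H3} to those which contain some $e_\gamma$. Together with \eqref{prod}, this gives
\begin{equation}\label{near}
\sum_{|\beta|\le4}\|Z^\beta\cP G_j\|_{L^2}\le Cr_j(\phi_j\overline S_j+E_j).
\end{equation}

We use \eqref{near} when $r_j\simeq r$. For the other indices the kernel of $\cP$ is smooth. If $r_j\ll r$, then $|Z^\beta\cP G_j|\le Cr^{-2}\|G_j\|_{L^1}$ on $\cA_r$. If $r_j\gg r$, then $\cP G_j$ is even in $z$, so on $\cA_r$
\[
|Z^\beta(\cP G_j-\cP G_j(0))|\le Cr^2r_j^{-4}\|G_j\|_{L^1}.
\]
The constants $\e\cP G_j(0)$ with $r_j\gg r$ add up to $(S(r)-1)\na U$, up to an error bounded by $C\e r^{-2}\sum_{r_j\simeq r}\|G_j\|_{L^1}$. Therefore
\[
E(r)\le C\e\sum_j\min\Bigl\{\frac r{r_j},\frac{r_j}r\Bigr\}^2(\phi_j\overline S_j+E_j).
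\]

The function $\log(\phi\overline S)$ has Lipschitz constant at most $13/10$ with respect to $\log r$. The number $\mathcal E=\sup_rE/(\phi\overline S)$ is finite, because $E=O(r^2)$ at zero and $E=O(r^{-2})$ at infinity. Hence $\mathcal E\le C\e(1+\mathcal E)$, and so $E\le C\e\phi\overline S$.

By \eqref{S} and \eqref{prod}, we now have $|S(r')-S(r)|\le C\e\phi(r)\overline S(r)$ for $r/2\le r'\le2r$. Summing over dyadic scales gives $\overline S\le|S|+C\e\overline S$, so $\overline S\le2|S|$. Since $S=1$ for large $r$, it follows that $S>0$ and $E\le C\e\phi S$.

By \eqref{sob}, $\cM(u)=S(\cM(U)+O(\e))$ on $\supp w$, and there $\cos(4\arg z)\geq1/2$. Thus \eqref{kernel} and \eqref{S} give \eqref{E4} and the monotonicity of $S$.

Next, $v_r$ has mean zero on $\cA_r$, and
\[
q_1+S=\frac{v_r^1}x,\qquad q_2-S=\int_0^1\p_yv_r^2(x,\lambda y)\,d\lambda=-\int_0^1\p_xv_r^1(x,\lambda y)\,d\lambda.
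\]
The inequalities of Poincar\'e and Minkowski give \eqref{E1}. The one-dimensional Sobolev inequality, applied in $x$ and in $y$, gives $|Z^\beta v_r^1|\le CrE$ on $\cC_r$ for $|\beta|\le3$. This proves \eqref{E2}.

Finally, $\pi$ is also obtained from $\e\sum G_j$ by a multiplier of order zero. We have $\|G_j\|_{L^2}+\|Z_1G_j\|_{L^2}\le Cr_j\phi_j^{1/2}S(r_j)$. The same decomposition as above therefore gives $\|Z_1\pi\|_{L^2(\cA_r)}\le Cr\phi^{1/2}S$. The first component of the Stokes system is
\[
\p_y\bigl(2(1+\e w)\cM_{12}(u)\bigr)=\p_x\pi-\p_x\bigl(2(1+\e w)\cM_{11}(u)\bigr).
\]
Its right-hand side is $O(\phi^{1/2}S)$ in $L^2(\cC_r)$. Since $\cM_{12}(u)$ is odd in $y$ and $|Z_2w|\le C$, Hardy's inequality gives \eqref{E3}.
\end{proof}

\begin{lem}\label{prop}
Let $\e$ be small and $\phi_0\le\phi_*/2$. The solution of \eqref{ST} exists up to the first time $t_2$ at which $\max_a\vf(a,t_2)=\phi_*$, and $t_2\le\log(1/\phi_0)$. On $[0,t_2]$ the bounds \eqref{H1}--\eqref{H3} hold, and
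\begin{equation}\label{dA}
|\p_tA-S(\xi)|\le C\e\vf S(\xi),\qquad|a\p_aA|\le C\e\vf.
\end{equation}
\end{lem}

\begin{proof}
The bounds \eqref{H1}--\eqref{H3} hold strictly at $t=0$. Assume that they hold on $[0,t]$, together with $\vf\le\phi_*$. Since $\p_tA=-q_1(\xi,0)$, the first bound in \eqref{dA} follows from \eqref{E2}. In particular
\begin{equation}\label{mono}
S(\xi)\le\p_t\log\vf\le3S(\xi),\qquad\int_0^t\vf^\gamma S(\xi)\,dt'\le\frac{\vf(a,t)^\gamma}\gamma\quad(\gamma>0).
\end{equation}

We have $\p_t\log(1-a\p_aA)=Z_1q_1(\xi,0)$. So \eqref{E2} and \eqref{mono} give the second bound in \eqref{dA}.

Along a trajectory starting in $Q_a$, the vector $q-(-\p_tA,\p_tA)$ and the derivatives of $q$ of order one and two in logarithmic coordinates are $O(\e\vf S(\xi))$. By \eqref{mono}, the left-hand side of \eqref{H2} is therefore at most $C\e\vf$.

The function $e_\beta$ vanishes initially and satisfies
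\[
(\p_t+u\cdot\na)e_\beta=-\sum_{i=1,2}\ \sum_{0\neq\gamma\le\beta}\binom\beta\gamma Z^\gamma q_i\,Z_iZ^{\beta-\gamma}w.
\]
If $|\gamma|\le2$, we use \eqref{E2} and the $L^2$ bound on the derivatives of $w$. If $|\gamma|\geq3$, we use \eqref{E1} and the $L^\infty$ bound on the derivatives of $w$ of order at most two. Since the flow preserves area,
\[
\frac d{dt}\|e_\beta\|_{L^2(X_tQ_a)}\le C\e\,\xi\vf\,S(\xi).
\]
Now $\xi\vf=a\vf_0^{1/2}\vf^{1/2}$. Hence \eqref{mono} bounds the left-hand side of \eqref{H3} by $C\e\xi\vf$.

For small $\e$, all three bounds are thus improved. They keep the support of $w$ in a compact set which does not meet the axes, and there they control $\|w\|_{H^4}$. So the solution continues as long as $\vf\le\phi_*$. Finally, $S\geq1$ and \eqref{mono} give $\vf(1,t)\geq\phi_0e^t$, which bounds $t_2$.
\end{proof}

\section{The amplification of the strain}\label{Sect6}

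We now choose $\alpha$ so that the bow tie reaches a definite opening angle on a long range of scales at the same time.

\begin{lem}\label{gain}
For small $\e$ there are $\alpha,\delta,c_2\in]0,1[$, depending on $\e$, with the following property. If $R$ is large and $\phi_0\le\delta/2$, there is $t_1\in]0,t_2[$ such that
\begin{equation}\label{gain1}
S(0,t)\geq R^{c_2}\quad\text{on }[t_1,t_2],\qquad\int_{t_1}^{t_2}S(0,t)\,dt\geq\frac\alpha{12}\log R.
\end{equation}
Moreover $S(0,t)\le R^{1/10}$ on $[0,t_2]$.
\end{lem}

\begin{proof}
By Lemma \ref{ell}, $S$ changes by a factor at most $1+C\e$ on each of the $O(\log R)$ dyadic annuli which meet $\supp w$. This gives the upper bound.

Let $L$ be a large constant, to be fixed independently of $\e$. Assume that $\e L$ is small, and set $\alpha=\e\phi_*/(2L)$. Let $e^L/R\le a\le1$. By \eqref{dA} and Lemma \ref{ell}, $\vf$ and $S(\xi)$ vary by a factor at most $2$ on $[e^{-L}a,a]$.

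The annulus $\{\xi(e^{-L}a)<|z|<\xi(a)\}$ contains at least $L-C$ non-overlapping sets $X_tQ_b$. On each of them $|z|\simeq\xi(b)$, and the integral of $w$ is conserved and comparable to $b^2\vf_0(b)=\xi(b)^2\vf(b)$. Hence \eqref{E4} gives
\begin{equation}\label{block}
S(\xi(e^{-L}a))-S(\xi(a))\geq c(L-C)\,\e\,\vf(a)S(\xi(a)).
\end{equation}
Fix $L$ so large that \eqref{block}, \eqref{dA} and \eqref{mono} imply
\[
\p_t\bigl(A(e^{-L}a)-A(a)\bigr)\geq3\e\vf(a)S(\xi(a))\geq\e\,\p_t\vf(a).
\]
Integrating in time, we obtain
\begin{equation}\label{up}
\log\frac{\vf(e^{-L}a,t)}{\vf(a,t)}\geq2\e\bigl(\vf(a,t)-\phi_0\bigr)-\frac{\e\phi_*}2.
\end{equation}

By \eqref{H1}, the function $\vf(\cdot,t_2)$ increases on $]0,1/R]$ and decreases on $[1,\infty[$. By \eqref{up}, it cannot attain its maximum $\phi_*$ in $[e^L/R,1]$. So the maximum is attained in $[1/R,e^L/R]$, and
\begin{equation}\label{end}
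\vf(1/R,t_2)\geq\phi_*/2.
\end{equation}

On the other hand, \eqref{dA} gives $a\p_a\log\vf\geq\alpha-2C\e\vf$ on $]1/R,1[$. Choose $\delta=\min\{\phi_*/2,\ \alpha/(4C\e)\}$. Then, for $1/R\le a'\le a\le1$,
\begin{equation}\label{down}
\vf(a,t)\le\delta\quad\Longrightarrow\quad\vf(a',t)\le\vf(a,t)\,(a'/a)^{\alpha/2}.
\end{equation}
By \eqref{end} and \eqref{down}, $\vf(R^{-1/2},t_2)>\delta$. Let $t_1<t_2$ be the time at which $\vf(R^{-1/2},t_1)=\delta$.

Then \eqref{down} gives $\vf(1/R,t_1)\le\delta R^{-\alpha/4}$. Together with \eqref{end}, \eqref{mono} and $S(\xi)\le S(0)$, this proves the second inequality of \eqref{gain1}.

The same implication shows that $\vf(a,t_1)\geq\delta$ for $R^{-1/2}\le a\le1$. This remains true at later times, because $\vf$ increases in $t$. We apply \eqref{block} on $\lfloor\log R/(2L)\rfloor$ consecutive blocks. Each block multiplies $S$ by at least $1+c\e\delta$, which proves the first inequality of \eqref{gain1}.
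\end{proof}

It remains to restore the ends of the filament and to make the velocity exactly linear near the origin and near infinity.

\begin{proof}[Proof of Proposition \ref{activ}]
Take $\alpha,\delta,c_2$ from Lemma \ref{gain}, and $\phi_1=\delta/2$.

\noindent$\bullet$ \underline{Truncation of the velocity.}
Put $r_-(t)=\xi(R^{-20},t)/100$ and $r_+(t)=100\,\xi(R,t)$. By \eqref{H1} and \eqref{H2}, the support of $w$ lies in $\{10r_-\le|z|\le r_+/10\}$, and
\begin{equation}\label{ends}
\phi(r_-)\le CR^{-17},\qquad\phi(r_+)\le CR^{-9/10}.
\end{equation}
Let $\psi$ be the odd stream function of $u$. Define $u^\flat=\na^\perp\psi^\flat$ by
\[
\psi^\flat=\psi+\chi(|z|/r_-)\bigl(S(0)xy-\psi\bigr)+\bigl(1-\chi(|z|/r_+)\bigr)(xy-\psi).
\]
Then $u^\flat=S(0)U$ in $B_{r_-}$, $u^\flat=U$ outside $B_{2r_+}$, and $u^\flat=u$ near $\supp w$.

For $|z|\le4r_-$ and for $|z|\geq r_+/2$, the function $\psi$ is biharmonic, and $S(|z|)$ equals $S(0)$ and $1$ respectively. Interior estimates and \eqref{E1} give
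\begin{equation}\label{flat}
|\na^i(\psi^\flat-\psi)|\le C_i\,\e\,\phi(|z|)S(|z|)\,|z|^{2-i}.
\end{equation}
Hence $u^\flat$ also satisfies \eqref{E1}--\eqref{E3}. Since $\phi$ decays like a power at zero and at infinity,
\[
\fd(w,u^\flat)\le\|\Delta(u^\flat-u)\|_{L^2}\le CS(0)\bigl(\phi(r_-)+\phi(r_+)\bigr).
\]

\noindent$\bullet$ \underline{The ends of the filament.}
Let $m$ be the transport of $m_0$ by $u^\flat$, and put $m'=m-w$. Initially $m'$ is supported where $|x|\le R^{-20}$ or $|x|\geq R$, and there $h$ is constant.

For a small constant $c$, the particles of the filament which start with $|x|\le cR^{-20}$ stay in $B_{r_-}$. Those which start with $|x|\geq R/c$ stay outside $B_{2r_+}$. This follows from \eqref{dA}, \eqref{mono} and \eqref{ends}. These two parts move linearly and remain straight. Thus
\begin{equation}\label{core}
m=F(y/h_-(t))\ \text{ in }B_{c'r_-},\qquad h_-(t)=h(0)\exp\int_0^tS(0,t')\,dt'\simeq r_-\phi(r_-),
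\end{equation}
for some constant $c'>0$, and $m=F(e^{-t}y/\phi_0)$ outside $B_{Cr_+}$.

The proof of \eqref{H2} applies to $u^\flat$ and to the remaining particles of $m'$. They occupy regions where $|x|\simeq r_\pm$ and $|y|\simeq r_\pm\phi(r_\pm)$, and there $|Z^\beta m'|\le C$ for $|\beta|\le2$.

With $\cM=\cM(u^\flat)$, we have the identity
\begin{equation}\label{id}
\dive(m'\cM)-\na(m'\cM_{22})=\bigl(2\p_x(m'\cM_{11})+\p_y(m'\cM_{12}),\ \p_x(m'\cM_{12})\bigr).
\end{equation}
The right-hand side vanishes on the straight parts. On the remaining regions we write $\p_xm'=Z_1m'/x$ and $\cM_{12}\,\p_ym'=Z_2m'\,\cM_{12}/y$, and we apply \eqref{E1} and \eqref{E3}. By \eqref{ends} and Lemma \ref{gain},
\begin{equation}\label{def}
\fd(m,u^\flat)\le CS(0)\bigl(\phi(r_-)^{1/2}+\phi(r_+)^{1/2}\bigr)\le CR^{1/10-9/20}\le R^{-1/4}.
\end{equation}
So $(m,u^\flat)$ is a local motion with thickness $\phi_0$, strain $t$ and radius $Cr_+\le R^2$.

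We next bound its size. Since $\phi_0\geq R^{-1}$ and $\xi=a(\vf_0/\vf)^{1/2}$, the numbers $r_\pm$ and $h_-$ lie between $R^{-C}$ and $R^C$. So do $|x|$ and $|y|$ on the part of the filament which is not straight. The bounds on $Z^\beta w$ and $Z^\beta m'$ therefore give
\[
\|w\|_{H^4}+\|m\|_{C^2}\le R^C.
\]
We differentiate \eqref{P} in $z$ and in $t$, and use $\p_tw=-u\cdot\na w$. This gives
\[
\|\na(u-U)\|_{H^4}+\|\p_t\na u\|_{H^3}+|\p_tS(0)|\le R^C.
\]
Hence the size of $(m,u^\flat)$ on $B_{R^2}$ is at most $R^C$.

\noindent$\bullet$ \underline{The amplifier.}
Take $c_0=\min\{c_2/2,\ \alpha/24\}$. By \eqref{gain1} there is $t_*\in[t_1,t_2]$ such that
\[
\theta(t)=\int_{t_*}^tS(0,t')\,dt'
\]
maps a subinterval $I$ of $[t_1,t_2]$ onto $[-c_0\log R,\,c_0\log R]$. The local motion in the statement is $(m,u^\flat)$ on $[0,t_*]$.

The length of $I$ is at most $2c_0R^{-c_2}\log R$, which tends to zero. Let $r=C'r_+(t_*)$, with $C'$ a large constant. For $t\in I$ and $|z|\geq r/8$, the pair $(m,u^\flat)$ is then a straight filament in the field $U$. We have $1\le r\le R^2$, by \eqref{ends} and the formula for $\xi$.

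For $t\in I$, replace $\psi^\flat$ by $\chi(4|z|/r)\psi^\flat$, and transport $m(t_*)$ by the new velocity. Nothing changes in $B_{r/6}$. In $\{|z|\geq r/8\}$ the new velocity is smooth at scale $r$ and has an odd stream function. There $|Z^\beta m|\le C$ for $|\beta|\le2$, and $|\cM_{12}|\le C|y|/r$. By \eqref{id} and \eqref{def}, the new motion has defect at most $C$.

We now parametrize this motion by $\theta$, which divides the velocity by $S(0,t)$, and we dilate $B_r$ to $B_1$. By \eqref{gain1}, the defect becomes at most $CR^{-c_2}\le R^{-c_0}$. The velocity is supported in $B_1$, and the size remains bounded by a fixed power of $R$.

On $I$, the radius $r_-$ differs from $r_-(t_*)$ by a factor at most $CR^{c_0}$. Put
\[
\varrho=\frac{r_-(t_*)}{Rr},\qquad h=\frac{h_-(t_*)}r.
\]
By \eqref{core}, the motion equals $(F(e^{-\theta}y/h),U)$ in $B_\varrho$. By \eqref{ends}, $R^{-C}\le h\le CR^{-16}\varrho$. Taking $C_0$ large, we have obtained an amplifier of order $R$, carried by $m(t_*)$ in $B_r$. This proves Proposition \ref{activ} and completes the proof of Theorem \ref{thm1}.
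\end{proof}

\end{document}
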